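\documentclass{amsart}

\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\bH}{{\mathbb{H}}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\fN}{{\mathfrak{N}}}
\newcommand{\cB}{{\mathcal{B}}}

\title{Hyperbolic manifolds in cobordism classes with even Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
The description of an involution with codimension-one fixed point set as the double of a cobordism is applied to arithmetic hyperbolic manifolds and combined with a calculation in bordism theory to show that every closed manifold of dimension at least three with even Euler characteristic is cobordant to a closed, connected, hyperbolic manifold. In particular, every unoriented cobordism class of odd dimension at least three has a hyperbolic representative.
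\end{abstract}
\maketitle

\section{Introduction}
We use involutions with codimension-one fixed point set to construct closed hyperbolic manifolds in prescribed cobordism classes. Manifolds are smooth, hyperbolic means of constant curvature $-1$, and cobordism is unoriented unless we say otherwise.

Closed flat manifolds all bound, by a theorem of G. Hamrick and D. Royster \cite{HR}. On the other hand P. Ontaneda \cite{On} showed that, in dimensions at least two, every cobordism class contains manifolds with curvature arbitrarily close to $-1$. It is natural to ask which classes contain manifolds with curvature exactly $-1$. The strongest answer known to us is that of J. G. Chen \cite{Ch}, who found a closed hyperbolic $n$-manifold that does not bound for each $n\ge 4$ with $n\not\equiv 3 \pmod 4$. He left open whether there is such a manifold in the remaining dimensions.

Our model is the mapping torus of an involution $a$ of a closed manifold $N$. It consists of two copies of $N\times I$, glued by the identity at one end and by $a$ at the other, and it carries a new involution that exchanges the two copies. In his classification of involutions on tori, A. Edmonds \cite{Ed} replaces the product $T^{n-1}\times I$ by a cobordism, recognized and controlled by means of the universal cover, whose double is again a torus. Similarly, we replace $N\times I$ by a hyperbolic cobordism with totally geodesic boundary. The resulting twisted double is hyperbolic and is cobordant to the mapping torus. All the involutions already present survive, so the process can be repeated indefinitely. Starting from a right-angled pentagon, we obtain hyperbolic representatives for certain $\RP^{2}$-bundles over flat manifolds.

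We will show that these bundles span exactly the classes with even Euler characteristic. It follows that for $n\ge3$ every such class contains a closed, connected, hyperbolic $n$-manifold. When $n$ is odd this accounts for all classes. When $n$ is even it accounts for a subgroup of index two, and we do not decide whether the other coset is reached. In particular, non-bounding hyperbolic manifolds exist in every dimension $n\ge 4$. Starting instead from a right-angled dodecahedron, we also obtain orientable non-bounding examples for $n=9$, $n=11$ and all $n\ge 13$. These are all the dimensions in which such examples could exist, apart from $5$ and $10$.

\section{Hyperbolic cobordisms}
Let $\varphi=(1+\sqrt5)/2$. For $m\ge2$ consider the quadratic form
\[
q_{m}=-\varphi x_{0}^{2}+x_{1}^{2}+\dots+x_{m}^{2}.
\]
Let $\bH^{m}$ be one sheet of $\{q_{m}=-1\}$, and let $\Gamma_{m}$ be the group of matrices over $\bZ[\varphi]$ that preserve $q_{m}$ and $\bH^{m}$. The Galois conjugate of $q_{m}$ is definite, so $\Gamma_{m}$ is a cocompact arithmetic lattice of simplest type. We regard $\bH^{m}$ as the hyperplane $x_{m+1}=0$ of $\bH^{m+1}$. Its stabilizer in $\Gamma_{m+1}$ is $\Gamma_{m}\times\langle r\rangle$, where $r$ changes the sign of $x_{m+1}$.

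\begin{defn}
A \emph{$\Gamma_{m}$-manifold} is a compact manifold with an atlas of charts in $\bH^{m}$ whose transition maps are locally given by elements of $\Gamma_{m}$. At boundary points the charts are to take values in the half-space $x_{m}\ge0$. An \emph{isomorphism} is a diffeomorphism given locally, in these charts, by elements of $\Gamma_{m}$.
\end{defn}

A closed, connected $\Gamma_{m}$-manifold has the form $\bH^{m}/\Pi$, with $\Pi$ torsion-free and of finite index in $\Gamma_{m}$, and its automorphisms lift to elements of $\Gamma_{m}$. The boundary of a $\Gamma_{m+1}$-manifold is a totally geodesic $\Gamma_{m}$-manifold. If boundary components are identified in pairs by isomorphisms, the result is again a $\Gamma_{m+1}$-manifold, as one sees by composing the charts on one side with $r$.

We need two published facts about a convex cocompact subgroup $F$ of $\Gamma_{m}$.
\begin{enumerate}
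\item[(a)] The subgroup $F$ is separable, that is, closed in the profinite topology of $\Gamma_{m}$. See N. Bergeron, F. Haglund and D. Wise \cite{BHW}.
\item[(b)] The group $F$ is good in the sense of Serre, that is, $F$ and its profinite completion have the same cohomology with coefficients in any finite module. Indeed, $\Gamma_{m}$ is word hyperbolic and virtually compact special \cite{BHW,HW12}, the latter property passes to quasiconvex subgroups \cite{HW08}, and virtually compact special groups are good \cite{MZ}.
\end{enumerate}
The following argument combines the criterion of P. Scott \cite{Sc} with the method used by A. Kolpakov, A. Reid and L. Slavich \cite{KRS} to embed arithmetic manifolds as geodesic hypersurfaces.

\begin{thm}[Passage to a closed manifold]\label{thm:closed}
Let $F\subset\Gamma_{m}$ be torsion-free and convex cocompact, and let $C\subset\bH^{m}/F$ be compact. Then $\Gamma_{m}$ has a normal subgroup $K$ of finite index, consisting of orientation-preserving elements, such that $FK$ is torsion-free and $C$ embeds in the closed manifold $\bH^{m}/FK$.
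\end{thm}
\begin{proof}
Let $\overline F$ be the closure of $F$ in the profinite completion $\widehat\Gamma_{m}$. Applying (a) to the subgroups of finite index in $F$, we see that $\overline F$ is the profinite completion of $F$ and that $\overline F\cap\Gamma_{m}=F$. Since $F$ has finite cohomological dimension, so does $\overline F$, by (b). Hence $\overline F$ is torsion-free.

The group $\Gamma_{m}$ is residually finite and has finitely many conjugacy classes of nontrivial torsion elements. The union $Z$ of their conjugacy classes in $\widehat\Gamma_{m}$ is therefore a compact set of nontrivial torsion elements, and it misses $\overline F$. Choose a compact set $D\subset\bH^{m}$ mapping onto $C$, and let $E$ be the finite set of those $\gamma\in\Gamma_{m}-F$ for which $\gamma D$ meets $D$. Then $E$ also misses $\overline F$. By compactness, $\overline F\,\overline K$ misses $Z\cup E$ for every sufficiently small open normal subgroup $\overline K$. Take $\overline K$ so small that in addition $K=\overline K\cap\Gamma_{m}$ preserves orientation. Then $FK$ is torsion-free, and two points of $D$ that are equivalent under $FK$ are equivalent under $F$.
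\end{proof}

\begin{cor}[Equivariant cobordisms]\label{cor:equivariant}
Let a finite group $A$ act by automorphisms on a closed, connected $\Gamma_{m}$-manifold $N$ that does not bound equivariantly. Then $A$ acts by automorphisms on a connected $\Gamma_{m+1}$-manifold $Q$ whose boundary consists, equivariantly, of two copies of $N$. If $N$ is orientable, then $Q$ may be taken orientable.
\end{cor}
\begin{proof}
Write $N=\bH^{m}/\Pi$, and let $\Pi^{+}\subset\Gamma_{m}$ be the group of all lifts of elements of $A$. Apply Theorem \ref{thm:closed} to $\Pi\subset\Gamma_{m+1}$, taking for $C$ a closed collar neighborhood of $N$ in $\bH^{m+1}/\Pi$. We obtain a closed, connected manifold $X=\bH^{m+1}/\Pi K$ containing $N$ as a two-sided hypersurface. It is orientable if $N$ is. Since $\Pi^{+}$ normalizes both $\Pi$ and $K$, the action of $A$ extends to $X$, and it preserves each side of $N$. Let $Q$ be $X$ cut open along $N$. If $Q$ were disconnected, each of its two components would be an $A$-manifold with boundary $N$.
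\end{proof}

\begin{cor}[Connecting cobordisms]\label{cor:connecting}
Given closed, connected $\Gamma_{m}$-manifolds $N$ and $L$, there is a connected $\Gamma_{m+1}$-manifold $Q$ with two distinct boundary components isomorphic to $N$ and $L$, and possibly others. If $N$ and $L$ are orientable, then $Q$ may be taken orientable.
\end{cor}
\begin{proof}
Write $N=\bH^{m}/\Pi_{1}$ and $L=\bH^{m}/\Pi_{2}$. Choose a loxodromic $g\in\Gamma_{m+1}$ whose attracting and repelling points $\xi_{+}$ and $\xi_{-}$ do not lie in $\partial\bH^{m}$. Each $\Pi_{i}$ acts freely and properly discontinuously on the complement of $\partial\bH^{m}$ in the compactification of $\bH^{m+1}$. So $\xi_{\pm}$ have closed half-space neighborhoods $U_{\pm}$, disjoint from the closure of $\bH^{m}$, such that the $\Pi_{1}$-translates of $U_{+}$ are pairwise disjoint, as are the $\Pi_{2}$-translates of $U_{-}$. Let $U'$ be the closed half-space opposite to $U_{+}$. After replacing $g$ by a power we have $g^{-1}U'\subset U_{-}$. Then the translates of $U'$ under $g\Pi_{2}g^{-1}$ are pairwise disjoint and miss $g\bH^{m}$.

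By the Klein combination theorem \cite{Ma}, $\Pi_{1}$ and $g\Pi_{2}g^{-1}$ generate their free product $F$, which is torsion-free and convex cocompact. The manifold $\bH^{m+1}/F$ is obtained by deleting the interior of $U_{+}$ from $\bH^{m+1}/\Pi_{1}$, deleting the interior of $U'$ from $\bH^{m+1}/g\Pi_{2}g^{-1}$, and gluing along the common bounding hyperplane. It therefore contains $N$ and $L$ as disjoint two-sided hypersurfaces. By Theorem \ref{thm:closed} the same is true of a closed, connected manifold $\bH^{m+1}/FK$, which is orientable if $N$ and $L$ are. Cut it along $N\cup L$. The dual graph is connected and has two edges, so some component is adjacent to both hypersurfaces.
\end{proof}

\section{Involutions}
Let an elementary abelian $2$-group $A$ act on a closed manifold $N$, and let $a\in A$. We write the mapping torus of $a$ as
\[
T_{a}(N)=(S^{1}\times N)/\big((z,x)\sim(-z,ax)\big),
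\]
where $S^{1}$ is the unit circle in $\mathbb C$. The group $A\times C_{2}$ acts on it, with $A$ acting on the second coordinate and the generator $\sigma$ of $C_{2}$ acting by $z\mapsto\bar z$. This construction is due to P. Conner and E. Floyd \cite{CF}. It applies equally to $A$-cobordisms, so the equivariant cobordism class of $T_{a}(N)$ depends only on that of $N$.

We begin with an equivariant form of a standard fact about cutting and pasting.

\begin{lemma}[Twisted doubles]\label{lemma:double}
Let $Q$ be a compact manifold and $f$ a diffeomorphism of $\partial Q$. Then $Q\cup_{f}Q$ is cobordant to the mapping torus of $f$. If $A$ acts on $Q$, and $f$ is equivariant with $f^{2}=1$, then the cobordism is $(A\times C_{2})$-equivariant. Here $\sigma$ exchanges the two copies of $Q$ and reflects the interval in the mapping torus.
\end{lemma}
\begin{proof}
In $Q\times[0,1]$ identify $(x,t)$ with $(f(x),1-t)$ for $x\in\partial Q$ and $0\le t\le 1/3$, and smooth the corners. The boundary of the result has two parts. One is $Q\cup_{f}Q$, formed from $Q\times\{0,1\}$. The other is the mapping torus, formed from $\partial Q\times[1/3,2/3]$. In the equivariant case the action of $A$ and the involution $(x,t)\mapsto(x,1-t)$ respect the identifications.
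\end{proof}

\begin{prop}[Hyperbolic mapping tori]\label{prop:step}
Let an elementary abelian $2$-group $A$ act by automorphisms on a closed, connected $\Gamma_{m}$-manifold $N$ that does not bound equivariantly, and let $a\in A$. Then $T_{a}(N)$ is equivariantly cobordant to a closed, connected $\Gamma_{m+1}$-manifold $N'$ on which $A\times C_{2}$ acts by automorphisms.

If $N$ is orientable and $a$ preserves orientation, then $N'$ may be taken orientable. In that case $\sigma$ reverses orientation, and an element of $A$ preserves the orientation of $N'$ exactly when it preserves that of $N$.
\end{prop}
\begin{proof}
Take $Q$ from Corollary \ref{cor:equivariant}. Let $f$ be the identity on one boundary component and $a$ on the other, and put $N'=Q\cup_{f}Q$. This is a closed, connected $\Gamma_{m+1}$-manifold, and $A\times C_{2}$ acts on it by automorphisms. By Lemma \ref{lemma:double} it is equivariantly cobordant to the disjoint union of $T_{a}(N)$ and $S^{1}\times N$. The latter bounds $D^{2}\times N$ equivariantly.

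In the orientable case $f$ preserves the orientation of $\partial Q$, so we may orient $N'$ by giving the two copies of $Q$ opposite orientations. The statements about the action follow, since $A$ preserves each boundary component of the connected manifold $Q$.
\end{proof}

\begin{remark}
The idea of changing a cobordism class by regluing along a geodesic hypersurface with an involution, the hypersurface being supplied by \cite{KRS}, is Chen's \cite{Ch}. In Proposition \ref{prop:step} the group is enlarged at each step and the whole equivariant class is determined. This is what will allow us to identify the outcome of any number of steps.
\end{remark}

To start the process we use two small covers, in the sense of M. Davis and T. Januszkiewicz \cite{DJ}. Let $H_{m}\approx C_{2}^{m}$ be the group acting on $\RP^{m}$ by changing the signs of the homogeneous coordinates. It is generated by the coordinate reflections $h_{0},\dots,h_{m}$, any $m$ of which form a basis.

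\begin{lemma}[Initial actions]\label{lemma:seed}
For $m=2$ and $m=3$ there is a closed, connected $\Gamma_{m}$-manifold $S_{m}$, with an action of $H_{m}$ by automorphisms, that is equivariantly cobordant to $\RP^{m}$. Moreover $S_{3}$ is orientable, and each $h_{i}$ reverses its orientation.
\end{lemma}
\begin{proof}
Let $e_{0},\dots,e_{m}$ be the coordinate vectors. The vectors
\[
(\varphi-1)e_{0}+\varphi e_{1},\quad e_{2}-e_{1},\quad\dots,\quad e_{m}-e_{m-1},\quad -e_{m}
\]
have $q_{m}$-values $2,\dots,2,1$, so the reflections in them lie in $\Gamma_{m}$. Their inner products show that these reflections generate the Coxeter group $[5,4]$ when $m=2$ and $[5,3,4]$ when $m=3$. (Compare V. Bugaenko \cite{Bu}.) Thus $\Gamma_{m}$ contains the group $W$ generated by the reflections in the faces of a regular right-angled pentagon or dodecahedron, respectively.

Color the faces with $h_{0},\dots,h_{m}$ so that adjacent faces have different colors. This defines an epimorphism $W\to H_{m}$ that is injective on vertex stabilizers, and so has torsion-free kernel. Let $S_{m}$ be the quotient of $\bH^{m}$ by the kernel. The fixed points of $H_{m}$ correspond to the vertices of the polytope. At a vertex where the color $h_{i}$ is missing, the tangent representation is the same as at the $i$th coordinate point of $\RP^{m}$. By a theorem of R. Stong \cite{St70}, two actions of $C_{2}^{m}$ with isolated fixed points are equivariantly cobordant if each tangent representation occurs the same number of times in both, modulo $2$. So it suffices that each color be missing at an odd number of vertices.

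For the pentagon use the colors $h_{0},h_{1},h_{2},h_{1},h_{2}$ in cyclic order. The three counts are then $3$, $1$ and $1$. For the dodecahedron use any coloring with four colors. At most three faces are pairwise disjoint, so each color occurs on exactly three of the twelve faces and is missing at $20-15=5$ vertices. Finally, $H_{3}$ has a character taking every $h_{i}$ to $-1$, namely its orientation character on $\RP^{3}$. This pulls back to the orientation character of $W$, which gives the last assertion.
\end{proof}

The next result will let us represent a sum of classes by a connected manifold.

\begin{prop}[Sums]\label{prop:sum}
For $1\le i\le t$ let $a_{i}$ be an automorphism of a closed, connected $\Gamma_{m}$-manifold $N_{i}$. Then the disjoint union of the mapping tori of the $a_{i}$ is cobordant to a closed, connected $\Gamma_{m+1}$-manifold. This manifold may be taken orientable if every $N_{i}$ is orientable and every $a_{i}$ preserves orientation.
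\end{prop}
\begin{proof}
We may assume $t\ge1$, since the mapping torus of an identity map bounds. Put $L=N_{1}$. By Corollary \ref{cor:connecting} there are connected $\Gamma_{m+1}$-manifolds $Q_{i}$ with distinct boundary components $N_{i}$ and $L_{i}\cong L$. Let $Q$ be their disjoint union. Define $f\colon\partial Q\to\partial Q$ to be $a_{i}$ on $N_{i}$, the given identification $L_{i}\to L_{i+1}$ on $L_{i}$ (indices modulo $t$), and the identity elsewhere.

In the closed $\Gamma_{m+1}$-manifold $Q\cup_{f}Q$, the first copy of $Q_{i}$ is attached to the second copies of both $Q_{i}$ and $Q_{i+1}$. Hence $Q\cup_{f}Q$ is connected. By Lemma \ref{lemma:double} it is cobordant to the mapping torus of $f$. This consists of the mapping tori of the $a_{i}$ together with some products with $S^{1}$, which bound. In the orientable case, orient the $Q_{i}$ so that they all induce the same orientation on $L$. Then $f$ preserves orientation and $Q\cup_{f}Q$ is orientable.
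\end{proof}

\section{Bundles over Bott manifolds}
Here we determine which cobordism classes are spanned by the relevant iterated mapping tori. We use R. Thom's description \cite{Th} of the cobordism ring $\fN_{*}$. It is a polynomial algebra over $\bZ_{2}$ with one generator in each positive dimension $n$ such that $n+1$ is not a power of $2$. A closed $n$-manifold can serve as this generator exactly when $s_{n}\neq0$, where $s_{n}$ is the sum of the $n$th powers of the Stiefel--Whitney roots of its tangent bundle.

\begin{defn}
Let $k\ge1$ and choose $c_{ij}\in\{0,1\}$ for $1\le i<j\le k$. Let $g_{j}$ be the involution of $T^{k}$ that sends $z_{j}$ to $-z_{j}$, conjugates each $z_{i}$ with $i<j$ and $c_{ij}=1$, and fixes the other coordinates. The $g_{j}$ generate a group $G\approx C_{2}^{k}$ acting freely, and $B=T^{k}/G$ is called a (real) \emph{Bott manifold}. We identify a character of $G$ with the associated real line bundle over $B$.
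\end{defn}

Forgetting $z_{1}$ exhibits $B$ as the circle bundle of a plane bundle over a $(k-1)$-manifold. Thus $B$ bounds and $\chi(B)=0$. The tangent bundle of $B$ is a sum of $k$ characters, all trivial on $g_{1}$ and hence pulled back from this $(k-1)$-manifold. A product of Bott manifolds is a Bott manifold.

An element of $\fN_{*}(\RP^{\infty})$ is the class $[M,L]$ of a closed manifold with a real line bundle. Let $\varepsilon[M,L]=[M]$. Let $\delta$ be the Smith homomorphism, which restricts $L$ to the zero set of a transverse section. Both maps are $\fN_{*}$-linear, and the product
\[
[M,L]\cdot[M',L']=[M\times M',L\otimes L']
\]
is $\fN_{*}$-bilinear. Let $\cB\subset\ker\varepsilon$ be the $\bZ_{2}$-span of the classes $[B,\ell]$, where $B$ is a Bott manifold and $\ell$ is a character. It is closed under products.

\begin{lemma}[Raising the degree]\label{lemma:shift}
Let $(B,\ell)$ be a Bott manifold with a character, or a point. Then there is a Bott manifold $B^{+}$ with a character $\ell^{+}$ such that $\delta[B^{+},\ell^{+}]=[B,\ell]$.
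\end{lemma}
\begin{proof}
Add a coordinate $z_{0}$ and a generator $g_{0}$ that changes its sign, and let $g\in G$ conjugate $z_{0}$ exactly when $\ell(g)=-1$. Let $\ell^{+}$ be $-1$ on $g_{0}$ and trivial on $G$. Then $\operatorname{Re}z_{0}$ is a transverse section of $\ell^{+}$. Its zero set is the quotient of $\{i\}\times T^{k}$ by the stabilizer of that subset, which consists of the elements $g$ with $\ell(g)=1$ and the elements $gg_{0}$ with $\ell(g)=-1$. This quotient is $B$, and $\ell^{+}$ restricts to $\ell$ on it.
\end{proof}

Starting from a point $B_{0}$ and applying the lemma repeatedly, we obtain classes $\beta_{j}=[B_{j},\ell_{j}]$ with $\delta\beta_{j}=\beta_{j-1}$ and $\varepsilon\beta_{j}=0$ for $j\ge1$. (These are real analogues of the bounded flag manifolds of N. Ray \cite{Ra}.) In particular $w_{1}(\ell_{j})^{j}[B_{j}]=1$, so the $\beta_{j}$ form an $\fN_{*}$-basis of $\fN_{*}(\RP^{\infty})$ by \cite[\S17]{CF}. Consequently every class $y$ satisfies
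\begin{equation}\label{eq:expand}
y=\sum_{l\ge0}(\varepsilon\delta^{l}y)\,\beta_{l}.
\end{equation}
Let $\tau$ be the $\fN_{*}$-linear map with $\tau\beta_{j}=\beta_{j+1}$. By \eqref{eq:expand}, $\tau y$ is the only class satisfying $\varepsilon\tau y=0$ and $\delta\tau y=y$. Hence $\tau[B,\ell]=[B^{+},\ell^{+}]$, and $\tau\cB\subset\cB$.

Although Bott manifolds bound, once equipped with line bundles they generate as much as they possibly could.

\begin{prop}[Generation by Bott manifolds]\label{prop:bott}
We have $\cB=\ker\varepsilon$. That is, $\mu\beta_{l}\in\cB$ for all $\mu\in\fN_{*}$ and all $l\ge1$.
\end{prop}
\begin{proof}
For $i,j\ge1$ put $u_{ij}=\varepsilon\delta(\beta_{i}\cdot\beta_{j})$. This class has dimension $d=i+j-1$ and is represented by a hypersurface in $B_{i}\times B_{j}$ dual to $x+y$, where $x=w_{1}(\ell_{i})$ and $y=w_{1}(\ell_{j})$. The tangent roots of $B_{i}$ and $B_{j}$ are pulled back from manifolds of dimensions $i-1$ and $j-1$, so their $d$th powers vanish. Therefore
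\[
s_{d}(u_{ij})=(x+y)^{d+1}[B_{i}\times B_{j}]=\binom{d+1}{i}\pmod 2 .
\]
If $d+1$ is not a power of $2$, this is odd for some $i$ with $1\le i\le d$. Thus the $u_{ij}$ generate the algebra $\fN_{*}$.

We now argue by induction on $\dim\mu$. The case of dimension zero holds by the construction of the $\beta_{l}$. In positive dimension it suffices to treat $\mu=\nu u_{ij}$, where $\dim\nu<\dim\mu$. By induction $\nu\beta_{i}\in\cB$, and hence $\cB$ contains
\[
(\nu\beta_{i})\cdot\beta_{j}=\mu\beta_{1}+\sum_{l\ge2}\nu\,\varepsilon\delta^{l}(\beta_{i}\cdot\beta_{j})\,\beta_{l}.
\]
Here we have used \eqref{eq:expand} and the fact that $B_{i}\times B_{j}$ bounds. For $l\ge2$ the coefficient of $\beta_{l}$ has dimension $\dim\mu+1-l<\dim\mu$, so these terms lie in $\cB$ by induction. Therefore $\mu\beta_{1}\in\cB$, and $\mu\beta_{l}=\tau^{l-1}(\mu\beta_{1})\in\cB$.
\end{proof}

We recall how to compute characteristic numbers of a projective bundle. Suppose $V\to B$ is a sum of line bundles with classes $\alpha_{0},\dots,\alpha_{m}$, where $B$ is any closed manifold of dimension $n-m$. Let $x$ be the class of the tautological line bundle over $P(V)$. The tangent bundle along the fibers has stable roots $x+\alpha_{i}$. Integration along the fibers sends $x^{m+p}$ to the complete symmetric polynomial of degree $p$ in the $\alpha_{i}$. Equivalently, it sends a polynomial $f(x)$ to the polynomial
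\[
\sum_{l}\frac{f(\alpha_{l})}{\prod_{i\ne l}(\alpha_{l}+\alpha_{i})}.
\]
For $m>0$ the roots of $B$ contribute nothing to $s_{n}$, so $s_{n}(P(V))$ is found by taking $f(x)=\sum_{i}(x+\alpha_{i})^{n}$ and evaluating on $[B]$.

\begin{prop}[$\RP^{2}$-bundles]\label{prop:rp2}
Every class in $\fN_{n}$ with even Euler characteristic is a sum of classes of bundles $P(\bR\oplus\ell\oplus\ell')$, where $\ell$ and $\ell'$ are characters on a Bott manifold.
\end{prop}
\begin{proof}
Let $P_{ij}$ be the class of $P(\bR\oplus\ell_{i}\oplus\ell_{j})$ over $B_{i}\times B_{j}$, where $i+j=n-2>0$ and the two line bundles come from the two factors. Call their classes $\alpha$ and $\beta$, and put $\gamma=\alpha+\beta$. The formula above shows that $s_{n}(P_{ij})$ is the coefficient of $\alpha^{i}\beta^{j}$ in the polynomial
\[
\frac{\alpha^{n}+\beta^{n}}{\alpha\beta}+\frac{\alpha^{n}+\gamma^{n}}{\alpha\gamma}+\frac{\beta^{n}+\gamma^{n}}{\beta\gamma}
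=\frac{\alpha^{n+1}+\beta^{n+1}+(\alpha+\beta)^{n+1}}{\alpha\beta(\alpha+\beta)} .
\]
This polynomial is nonzero unless $n+1$ is a power of $2$. Hence we may take $[\RP^{2}]$ as the generator of $\fN_{*}$ in dimension $2$, and some $P_{ij}$ as the generator in each higher dimension where there is one. The $P_{ij}$ have even Euler characteristic, since $\chi(B_{i}\times B_{j})=0$, while the powers of $[\RP^{2}]$ do not. It follows that every class with even Euler characteristic is a sum of classes $\mu P_{ij}$ with $\mu\in\fN_{*}$.

By symmetry we may suppose $i\ge1$. Proposition \ref{prop:bott} expresses $\mu\beta_{i}$ as a sum of classes $[B,\ell]$ with $B$ a Bott manifold. Taking the product with $B_{j}$ and forming projective bundles respects cobordism. So $\mu P_{ij}$ is the corresponding sum of the classes of $P(\bR\oplus\ell\oplus\ell_{j})$ over the Bott manifolds $B\times B_{j}$.
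\end{proof}

\begin{remark}
Conner and Floyd \cite{CF65} showed that the classes with even Euler characteristic are those that fiber over the circle, and $\RP^{2}$-bundles over arbitrary bases were studied by Stong \cite{St73}. What we need beyond such results is that the base can be taken to be a Bott manifold.
\end{remark}

Bundles with fiber $\RP^{2}$ are never orientable. To obtain orientable manifolds we use the fiber $\RP^{3}$. For a closed manifold $B$ with a line bundle $L$, put
\[
\Psi(B,L)=P\big(\bR^{2}\oplus L\oplus(L\otimes\det TB)\big).
\]
This induces an additive map $\Psi\colon\fN_{*}(\RP^{\infty})\to\fN_{*+3}$.

\begin{prop}[$\RP^{3}$-bundles]\label{prop:rp3}
If $n=9$, $n=11$ or $n\ge13$, then there is a Bott manifold $B$ of dimension $n-3$, with a character $\ell$, such that $\Psi(B,\ell)$ does not bound.
\end{prop}
\begin{proof}
By Proposition \ref{prop:bott} it suffices to find a class $y\in\ker\varepsilon$ of dimension $n-3$ with $\Psi(y)\neq0$. For any $(B,L)$ write $a=w_{1}(L)$, $w=w_{1}(B)$ and $b=a+w$. The roots along the fibers are $x,x,x+a,x+b$. Integration along the fibers sends $(x+a)^{n}$ to the complete symmetric polynomial of degree $n-3$ in $a,a,0,w$, and similarly for $(x+b)^{n}$. Hence
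\[
s_{n}(\Psi(B,L))=\sum_{0\le 2j\le n-3}(a^{2j}+b^{2j})\,w^{n-3-2j}\,[B].
\]
For $n=9$ the sum is $a^{4}w^{2}+a^{2}w^{4}+w^{6}$, and for $n=11$ it is $a^{4}w^{4}+a^{2}w^{6}$.

In these two cases take $B=\RP^{2}\times\RP^{n-5}$, let $L$ be the tautological bundle of the first factor, and put $y_{n}=[B,L]+[B,\bR]\in\ker\varepsilon$. Here $a^{3}=0$, and $w$ is the sum of the generators of the two factors. Thus $s_{n}(\Psi(y_{n}))=a^{2}w^{n-5}[B]=1$.

If $Z$ is closed and orientable, then $\Psi([Z]y)=[Z]\Psi(y)$. There are non-bounding orientable manifolds of dimensions $4$ and $5$, namely $\mathbb{CP}^{2}$ and $SU(3)/SO(3)$, and $\fN_{*}$ has no zero divisors. Multiplying $y_{9}$ and $y_{11}$ by products of these manifolds gives the required class for every $n\ge13$.
\end{proof}

\section{Cobordism classes of hyperbolic manifolds}
It remains to recognize the bundles of the preceding section as iterated mapping tori. Let $B=T^{k}/G$ be a Bott manifold. A homomorphism $\rho\colon G\to H_{m}$ determines a bundle
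\[
E_{\rho}=(T^{k}\times\RP^{m})/G
\]
over $B$. The bundles in Propositions \ref{prop:rp2} and \ref{prop:rp3} are of this form, with $m=2$ and $m=3$ respectively.

\begin{prop}\label{prop:realize}
Let $m=2$ or $3$, and let $n=k+m$. Then either $E_{\rho}$ bounds, or it is cobordant to the mapping torus of an automorphism $a$ of a closed, connected $\Gamma_{n-1}$-manifold $N$. If $m=3$ and $G$ preserves the orientation of $T^{k}\times\RP^{3}$, then we may take $N$ orientable and $a$ orientation-preserving.
\end{prop}
\begin{proof}
Put $E_{0}=\RP^{m}$ and $A_{0}=H_{m}$. For $1\le j\le k$ define
\[
a_{j}=\rho(g_{j})\prod_{i<j}\sigma_{i}^{c_{ij}}\in A_{j-1},\qquad E_{j}=T_{a_{j}}(E_{j-1}),\qquad A_{j}=A_{j-1}\times\langle\sigma_{j}\rangle,
\]
where $\sigma_{j}$ conjugates the new coordinate $z_{j}$. Comparing the definitions, we see that $E_{j}$ is the quotient of $T^{j}\times\RP^{m}$ by $g_{1},\dots,g_{j}$. In particular $E_{k}=E_{\rho}$.

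Suppose that $E_{\rho}$ does not bound. Then no $E_{j}$ bounds equivariantly, since all the later ones would then do so. By Lemma \ref{lemma:seed} and repeated use of Proposition \ref{prop:step}, each $E_{j}$ is $A_{j}$-equivariantly cobordant to a closed, connected $\Gamma_{m+j}$-manifold $N_{j}$ on which $A_{j}$ acts by automorphisms. Take $N=N_{k-1}$ and $a=a_{k}$.

For the last assertion, let $\omega$ be the character of $A_{k}$ that is $-1$ on every $h_{i}$ and every $\sigma_{i}$. The generator $g_{j}$ acts on the orientation of $T^{k}\times\RP^{3}$ by $\omega(a_{j})$, so the hypothesis says that $\omega(a_{j})=1$ for all $j$. The same two results then show inductively that $N_{j}$ may be taken orientable, with $A_{j}$ acting on its orientation by $\omega$.
\end{proof}

\begin{thm}\label{thm:main}
Let $n\ge3$. Every closed $n$-manifold with even Euler characteristic is cobordant to a closed, connected, hyperbolic $n$-manifold, which may be taken to be a finite cover of the arithmetic orbifold $\bH^{n}/\Gamma_{n}$. In particular, when $n$ is odd every class in $\fN_{n}$ contains a closed, connected, hyperbolic manifold.
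\end{thm}
\begin{proof}
By Proposition \ref{prop:rp2} the given class is a sum of classes $[E_{\rho}]$ with $m=2$. By Proposition \ref{prop:realize} it is therefore a sum of classes of mapping tori of automorphisms of closed, connected $\Gamma_{n-1}$-manifolds. Proposition \ref{prop:sum} replaces this sum by a single closed, connected $\Gamma_{n}$-manifold. The last statement holds because closed manifolds of odd dimension have Euler characteristic zero.
\end{proof}

For every $n\ge4$ there is a nonzero class in $\fN_{n}$ with even Euler characteristic, obtained by multiplying the generator $P_{ij}$ of dimension $4$ or $5$ by a power of $[\RP^{2}]$. Since $\fN_{3}=0$, and the surface $S_{2}$ does not bound, we obtain the following.

\begin{cor}
Let $n\ge2$. There is a closed hyperbolic $n$-manifold that is not the boundary of any compact manifold if and only if $n\ne3$.\qed
\end{cor}

In the orientable case we have the following.

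\begin{thm}\label{thm:oriented}
If $n=9$, $n=11$ or $n\ge13$, then there is a closed, connected, orientable, hyperbolic $n$-manifold that is not the boundary of any compact manifold.
\end{thm}
\begin{proof}
Take $B=T^{k}/G$ and $\ell$ from Proposition \ref{prop:rp3}, and let $w$ be the orientation character of $G$ on $T^{k}$. Then $\Psi(B,\ell)=E_{\rho}$, where
\[
\rho(g)=\operatorname{diag}\big(1,\,1,\,\ell(g),\,\ell(g)w(g)\big).
\]
This acts on the orientation of $\RP^{3}$ by its determinant, which is $w(g)$. So $G$ preserves the orientation of $T^{k}\times\RP^{3}$, and the orientable cases of Propositions \ref{prop:realize} and \ref{prop:sum} apply.
\end{proof}

\begin{remark}
The Pontryagin numbers of an oriented hyperbolic manifold vanish, so its oriented cobordism class has finite order. By C. T. C. Wall's calculation \cite{Wa}, the oriented cobordism group has torsion only for $n=5,9,10,11$ and $n\ge13$. Theorem \ref{thm:oriented} therefore leaves only the dimensions $5$ and $10$ undecided.
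\end{remark}

\begin{remark}
For even $n$, Theorem \ref{thm:main} shows that closed hyperbolic manifolds generate all of $\fN_{n}$ if and only if one of them has odd Euler characteristic. The construction here cannot supply such a manifold, because a twisted double always has even Euler characteristic.
\end{remark}

\end{document}
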